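\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=30mm,vmargin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\newtheorem{introconj}[introthm]{Conjecture}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\diam}{diam}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathbb N}

\begin{document}

\title{Spanning expanders of logarithmic girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Expanders, Girth, Averaging projections, Asymptotic expanders, Local Lemma.}

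\begin{abstract}
We prove that every expander has a spanning subgraph which is again an expander, and whose girth exceeds any prescribed multiple of the diameter of the original graph. This settles a conjecture of Benjamini, Fr\k{a}czyk and Kun, who established it for regular graphs with large expansion. Our bounds are polynomial, and they depend on the graph only through the ratio of its Cheeger constant to its maximal valency. We also prove the corresponding statement for asymptotic expanders.
\end{abstract}

\maketitle

\noindent\textit{Mathematics Subject Classification} (2020): 05C48, 05C38, 05C81, 05D40, 51F30.

\section{Introduction}

An infinite graph with positive Cheeger constant contains a tree with positive Cheeger constant, by a theorem of Benjamini and Schramm \cite{BS}. Gaboriau and Lyons \cite{GL} found invariant random forests with exponential branching in suitable Cayley graphs of all non-amenable groups, and so solved a measurable version of von Neumann's problem. Thus cycles are not needed for expansion in the infinite setting.

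A large finite expander must have cycles, but one can ask whether it needs short ones. Kun \cite{Kun} showed that expanders have spanning \emph{Lipschitz} subgraphs of large girth and large minimal valency. Here vertices at bounded distance may be joined, so the result need not be a subgraph. For actual subgraphs there is the following conjecture, in which $h(G)$ is the Cheeger constant of $G$ and $d(G)$ is its maximal valency.

\begin{introconj}[Benjamini--Fr\k{a}czyk--Kun \cite{BFK}]\label{conj}
For $d\in\N$ and $h>0$ there is $\delta>0$ such that every finite graph $G$ with $d(G)\leq d$ and $h(G)\geq h$ has a spanning subgraph $H$ with $h(H)\geq\delta$ and $\girth(H)\geq\delta\diam(G)$.
\end{introconj}

We have made the bound on the valency explicit, since Example~\ref{ex} shows that it cannot simply be omitted. In \cite{BFK} the conjecture is proved, by means of the Local Lemma, for regular graphs whose expansion is sufficiently large. We are not aware of a later result covering the general case. Our main theorem needs neither regularity nor large expansion, and it allows unbounded valency once the Cheeger constant is normalised.

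\begin{introthm}[Theorem~\ref{thm:main}]\label{intro:main}
There is an absolute constant $c>0$ with the following property. Let $G$ be a graph on $n$ vertices with $h(G)\geq\varphi\, d(G)>0$, and let $M\geq1$. Then $G$ has a spanning subgraph $H$ such that
\[
\girth(H)\geq M\log n,\qquad h(H)\geq c\,(\varphi^2/M)^{91},\qquad d(H)\leq c^{-1}\varphi^{-2}.
\]
\end{introthm}

The exponent has not been optimised, but a polynomial loss in $M$ is unavoidable (Section~\ref{sec:questions}). Since $\diam(G)\leq3\varphi^{-1}\log n$, we obtain:

\begin{introcor}[Corollary~\ref{cor:conj}]
Conjecture~\ref{conj} holds. Moreover, for every $K\geq1$ one can require $\girth(H)\geq K\diam(G)$, with a lower bound on $h(H)$ depending only on $K$ and $h/d$.
\end{introcor}

Our proof can be phrased in the language of Li, Nowak, \v{S}pakula and Zhang \cite{LNSZ}, who read expansion off the \emph{averaging projection}. By computing its corners, they show that this projection is quasi-local exactly when sets of definite proportion expand. Sequences with this property are called \emph{asymptotic expanders}.

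We exploit the fact that averaging projections pass to subsets. On an expander, a power of the random walk operator has finite propagation and is exponentially close to the averaging projection. Hence its rescaled compression to a sparse, evenly spread set $W$ is still very close to the averaging projection of $W$. From this point of view $W$ resembles a complete graph, however weak the expansion of $G$ may be. We draw a random graph $F$ on $W$ accordingly. The corner formula of \cite{LNSZ} bounds the probability that a set fails to expand in $F$, and the same approximation makes short cycles rare. Since $W$ is sparse, the edges of $F$ can be realised by long disjoint paths in $G$. The remaining vertices are then attached by small trees.

Several of the tools have a history. The Local Lemma was used against short cycles in \cite{Kun,BFK}, and to control the expansion of connected sets in \cite{FM,BL}. Routing along random walks in expanders goes back to Broder, Frieze and Upfal \cite{BFU}. Replacing independent edges by a sparse family of long walks is in the spirit of Bowen's approach to the Gaboriau--Lyons problem \cite{Bow}.

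Finally, the theorem extends to the sequences introduced in \cite{LNSZ}.

\begin{introthm}[Theorem~\ref{thm:asymptotic}]\label{intro:asymptotic}
Let $\{X_n\}_{n\in\N}$ be a sequence of connected asymptotic expander graphs of bounded valency, and let $M\geq1$. Then there are connected spanning subgraphs $H_n\subseteq X_n$ with $\girth(H_n)\geq M\log|X_n|$ which form a sequence of asymptotic expanders.
\end{introthm}

Section~\ref{sec:prelim} collects the standard tools. The set $W$ is constructed in Section~\ref{sec:net} and the graph $F$ in Section~\ref{sec:routing}. Theorem~\ref{intro:main} is proved in Section~\ref{sec:main} and Theorem~\ref{intro:asymptotic} in Section~\ref{sec:asymptotic}. Section~\ref{sec:questions} lists some open questions.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple unless stated otherwise, and have at least two vertices. Forests have infinite girth. Logarithms are natural.

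\subsection{Expansion and averaging projections}
Let $G$ be a graph with vertex set $V$. For $S\subseteq V$, let $\cut_G(S)$ be the number of edges with exactly one end in $S$. The \emph{Cheeger constant} of $G$ is
\[
h(G)=\min\{\cut_G(S)/|S| : 0<|S|\leq|V|/2\}.
\]
Let $\ell^2_0(V)$ be the space of functions with sum zero. By the Cheeger inequality \cite{Moh}, the spectrum of the Laplacian $\Delta_G$ on $\ell^2_0(V)$ lies in $[h(G)^2/(2d(G)),\,2d(G)]$.

We write $\chi_S$ for the characteristic function of $S$ and for the associated multiplication operator. For a finite set $W$, the \emph{averaging projection} $\Pi_W$ is the matrix on $W$ with all entries $1/|W|$. By \cite[Lemma~3.8]{LNSZ},
\begin{equation}\label{eq:corner}
\|\chi_A\Pi_W\chi_B\|=\frac{\sqrt{|A||B|}}{|W|}\qquad\text{for }A,B\subseteq W.
\end{equation}
For a matrix $Q$ we put $Q(x,A)=\sum_{y\in A}Q(x,y)$. The notation $Q^t$ always means a matrix power.

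\subsection{Probabilistic tools}
Consider finitely many independent random variables $\xi_i$. McDiarmid's inequality \cite{McD} states that if changing $\xi_i$ changes a function $f$ of these variables by at most $c_i$, then
\[
\PP(f-\mathbb Ef>a)\leq\exp\Big(-2a^2\Big/\sum_i c_i^2\Big)\qquad\text{for }a>0.
\]
Suppose that we are given finitely many events $E$, each determined by the variables indexed by a non-empty set $v(E)$. The \emph{load} of an index $i$ is
\[
\sum_{E\,:\,i\in v(E)}e^{|v(E)|/10}\,\PP(E).
\]

\begin{lem}[Local Lemma]\label{lem:LLL}
With positive probability none of the events occurs, provided that one of the following holds:
\begin{enumerate}
\item each event has probability at most $p$ and shares a variable with at most $D$ other events, where $ep(D+1)\leq1$;
\item every index has load at most $1/20$.
\end{enumerate}
\end{lem}

\begin{proof}
The first case is \cite[Corollary~5.1.2]{AS}. In the second, put $x_E=e^{|v(E)|/10}\PP(E)\leq1/20$, so that $1-x_E\geq e^{-2x_E}$. The product of $1-x_{E'}$ over the events $E'$ sharing a variable with $E$ is then at least $e^{-|v(E)|/10}$. Hence \cite[Lemma~5.1.1]{AS} applies.
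\end{proof}

\subsection{Three lemmas on graphs}
The first lemma serves only to make our bounds independent of the valency. It is the known repeated halving argument of \cite{HO,NOU}, and rests on the following case of a theorem of Marcus, Spielman and Srivastava \cite[Corollary~1.5]{MSS}. If vectors $u_i$ satisfy $\sum_i u_iu_i^*=I$ and $\|u_i\|^2\leq\delta$, then they can be split into two classes such that the sum over each class has norm at most $(2^{-1/2}+\delta^{1/2})^2$.

\begin{lem}\label{lem:sparsify}
There is an absolute constant $C$ such that every graph $G$ with $h(G)\geq\varphi\,d(G)>0$ has a spanning subgraph whose Laplacian has spectrum in $[\varphi^2b/C,\,b]$ on $\ell^2_0(V)$, for some $0<b\leq C\varphi^{-2}$.
\end{lem}

\begin{proof}
Suppose that the Laplacian $\Delta$ of some spanning subgraph has spectrum in $[a,b]$ on $\ell^2_0(V)$, where $a\geq144$. Apply the quoted theorem to the vectors $\Delta^{-1/2}(\chi_{\{x\}}-\chi_{\{y\}})$, one for each edge $xy$, with $\delta=2/a$. Both classes have sum at most $\frac12+3a^{-1/2}$, so both have sum at least $\frac12-3a^{-1/2}$. Keeping one class of edges, we may replace $[a,b]$ by
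\[
\big[(\tfrac12-3a^{-1/2})a,\ (\tfrac12+3a^{-1/2})b\big].
\]
This at least halves $a$, keeps it positive, and multiplies $b/a$ by at most $\exp(18a^{-1/2})$.

Start with $a=\varphi^2d(G)/2$ and $b=2d(G)$, and repeat while $a\geq144$. The sum of $a^{-1/2}$ over all steps is at most $\frac1{12}\sum_{j\geq0}2^{-j/2}<\frac13$. At the end we therefore have $a<144$ and $b/a\leq4e^6\varphi^{-2}$.
\end{proof}

\begin{lem}\label{lem:pieces}
Let $G$ be connected with at least $m$ vertices. Then its vertex set can be partitioned into connected sets with sizes between $m$ and $(d(G)+1)m$.
\end{lem}

\begin{proof}
Root a spanning tree. While at least $m$ vertices remain, remove a smallest set of size at least $m$ consisting of a vertex and all its remaining descendants. Such a set has at most $1+d(G)(m-1)$ elements. Add the final remainder, which has fewer than $m$ vertices, to the last set removed.
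\end{proof}

\begin{lem}\label{lem:clusters}
Let the vertex set of $H$ be partitioned into connected sets $D_w$, $w\in W$, of size at most $D$. Let $F$ be a graph on $W$ with $h(F)\geq\eta$, where $0<\eta\leq1$. Suppose that $H$ has an edge between $D_w$ and $D_{w'}$ for every edge $ww'$ of $F$. Then
\[
h(H)\geq\frac{\eta}{(d(F)+2)D}.
\]
\end{lem}

\begin{proof}
Let $S$ contain at most half of the vertices of $H$, and put $b=\cut_H(S)$. Split $W$ into $W_1$, $W_0$ and $W_*$ according to whether $D_w$ is contained in $S$, disjoint from $S$, or neither. Since each $D_w$ is connected, $|W_*|\leq b$. Let $Y$ be the smaller of $W_0$ and $W_1$. Then $\eta|Y|\leq\cut_F(Y)\leq b+d(F)b$. The sets $D_w$ with $w\in Y\cup W_*$ cover $S$ or its complement, so
\[
|S|\leq D(|Y|+|W_*|)\leq D(d(F)+2)b/\eta.\qedhere
\]
\end{proof}

\section{Compressing the averaging projection}\label{sec:net}

In this section and the next, $T$ is an integer larger than a suitable absolute constant, and all constants implied by $O(\cdot)$ are absolute. We put
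\begin{gather*}
k=\tau=T^2,\qquad L=T^4,\qquad g=L+1,\\
\eps=T^{-16},\qquad m=T^{80},\qquad\beta=e^{-T^3}.
\end{gather*}

\emph{We assume that $G$ is a connected graph on a set $V$ of $n\geq2m$ vertices, with $d(G)\leq T$. We also assume that $P$ is a symmetric stochastic matrix on $V$ such that $P(x,y)=0$ unless $x$ and $y$ are equal or adjacent, and such that $\|P-\Pi_V\|\leq1-1/T$.}

Balls of radius $r$ in $G$ have at most $T^{r+1}$ elements. Since $P^t-\Pi_V=(P-\Pi_V)^t$ for $t\geq1$, we have
\begin{equation}\label{eq:mixing}
\|P^t-\Pi_V\|\leq e^{-t/T},\qquad\text{and}\qquad P^t(x,y)\leq1/m\ \text{ for }t\geq\tau.
\end{equation}
By Lemma~\ref{lem:pieces}, we can fix a partition of $V$ into connected \emph{pieces} with sizes between $m$ and $2Tm$.

Let $\Gamma=\sum_{t=0}^LP^t$. This matrix is symmetric and non-negative, its row sums equal $g$, and $\|\Gamma\|=g$. For $U\subseteq V$ we define two functions on $V$, which measure how much the walks starting from distinct points of $U$ interfere:
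\[
\Phi_U(x)=\sum_{\substack{u,u'\in U\\u\neq u'}}\Gamma(x,u)\Gamma(x,u'),\qquad
\Psi_U(x)=\chi_U(x)\,\Gamma^2(x,U\setminus\{x\}).
\]

\begin{prop}\label{prop:net}
There is a set $W\subseteq V$ meeting every piece such that:
\begin{enumerate}
\item[(a)] $0.9\eps\leq P^t(x,W)\leq1.1\eps$ for all $x\in V$ and $t\geq L$;
\item[(b)] $\Gamma^2(w,W\setminus\{w\})\leq T^{-3}$ for all $w\in W$;
\item[(c)] $(P^t\Phi_W)(x)\leq3\eps^2g^2$ for all $x\in V$ and $t\geq L$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the probability measures $P^L(z,\cdot)$ for $z\in V$, together with the uniform measures on the pieces. Each such measure $\nu$ has $\|\nu\|_2^2\leq1/m$. For the first kind this follows from $\|\nu\|_2^2=P^{2L}(z,z)$ and \eqref{eq:mixing}.

Let $U$ contain each vertex independently with probability $\eps$. Put
\[
f_\nu=\sum_x\nu(x)\big(\Phi_U(x)+\Psi_U(x)\big),
\]
and let $E_\nu$ be the event that $|\nu(U)-\eps|>\eps/20$ or $f_\nu>3\eps^2g^2$. We have $\mathbb Ef_\nu\leq2\eps^2g^2$. Adding or removing a vertex $y$ changes $f_\nu$ by at most
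\[
c_y=2g(\Gamma\nu)(y)+g^2\nu(y)+(\Gamma^2\nu)(y),
\]
and $\|c\|_2\leq4g^2\|\nu\|_2$. By McDiarmid's inequality,
\[
\PP(E_\nu)\leq2\exp(-\eps^2m/200)+\exp(-\eps^4m/8)\leq3\exp(-T^{16}/8).
\]

The event $E_\nu$ depends only on the vertices within distance $2L$ of the support of $\nu$. Thus each event depends on at most $2Tm\cdot T^{3L+1}$ vertices, and each vertex affects at most $2T^{3L+1}$ events. The product of these bounds is less than $\exp(T^5)$. By Lemma~\ref{lem:LLL}(1), we can fix $U$ so that no $E_\nu$ occurs.

Now let $W=\{w\in U:\Psi_U(w)\leq T^{-3}\}$, so that (b) holds. For each $\nu$, Markov's inequality gives
\[
\nu(U\setminus W)\leq T^3f_\nu\leq3T^3\eps^2g^2\leq\eps/20.
\]
Hence $0.9\eps\leq\nu(W)\leq1.1\eps$. So $W$ meets every piece, and (a) holds for $t=L$. Since $\Phi_W\leq\Phi_U$, (c) holds for $t=L$ as well. Applying the stochastic matrix $P^{t-L}$ gives both statements for $t\geq L$.
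\end{proof}

Fix such a set $W$ and put $N=|W|$. Summing (a) over $x$ gives $0.9\eps n\leq N\leq1.1\eps n$. Define a symmetric non-negative matrix on $W$ by
\[
R(w,w')=P^{3L}(w,w')/(0.9\eps).
\]
Its row sums are at most $11/9$, by (a). Since $\chi_W\Pi_V\chi_W=(N/n)\Pi_W$, it follows from \eqref{eq:mixing} that
\begin{equation}\label{eq:compression}
\|R-\kappa\Pi_W\|\leq\frac{\beta^3}{0.9\eps}\leq\frac{\beta}{10},\qquad\text{where }\kappa=\frac{N}{0.9\eps n}\leq\frac{11}9.
\end{equation}

\begin{cor}\label{cor:R}
For $S\subseteq W$, $w\in W$ and $\ell\geq0$ we have
\[
\sum_{u\in S}R(u,S)\leq\frac43\,|S|\max\Big\{\frac{|S|}N,\beta\Big\}
\qquad\text{and}\qquad
R^\ell(w,w)\leq\beta^\ell+\frac{2^{\ell+1}}{\sqrt N}.
\]
\end{cor}

\begin{proof}
By \eqref{eq:corner} and \eqref{eq:compression}, $\|\chi_SR\chi_S\|\leq\kappa|S|/N+\beta/10$. This gives the first inequality, as $\frac{11}9+\frac1{10}<\frac43$.

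For $f\geq0$ on $W$ we have $\|Rf\|_1\leq2\|f\|_1$, and \eqref{eq:compression} gives $\|Rf\|_2\leq\beta\|f\|_2+2\|f\|_1/\sqrt N$. By induction, $\|R^\ell\chi_{\{w\}}\|_2\leq\beta^\ell+2^{\ell+1}/\sqrt N$, which implies the second inequality.
\end{proof}

\section{Routing an expander of large girth}\label{sec:routing}

From each $w\in W$ we start $k$ random walks of length $3L$ with transition matrix $P$, each conditioned to end in $W$. All these walks are independent. We denote them by $X^i=(X^i_0,\dots,X^i_{3L})$, where $i$ ranges over $W\times\{1,\dots,k\}$. For a walk starting at $w$, the event on which we condition has probability
\[
Z(w)=P^{3L}(w,W)\in[0.9\eps,1.1\eps].
\]
In particular, this walk ends at $w'$ with probability at most $R(w,w')$.

The sets of vertices visited by a walk during $[0,L]$, $[L,2L]$ and $[2L,3L]$ are called its \emph{first leg}, its \emph{middle} and its \emph{last leg}. The \emph{root} of the first leg is the starting point, and the root of the last leg is the end point. Let $F$ be the multigraph on $W$ with one edge $X^i_0X^i_{3L}$ for each $i$.

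\begin{lem}\label{lem:occupation}
Let $x\in V$ and $u,w\in W$.
\begin{enumerate}
\item If $X^i$ starts at $w$ and $t\leq2L$, then $\PP(X^i_t=x)\leq2P^t(w,x)$.
\item The expected number of legs with root $u$ that contain $x$ is at most $4k\Gamma(u,x)$.
\item The expected number of middles that contain $x$ is at most $3k\eps g$.
\end{enumerate}
\end{lem}

\begin{proof}
The probability in (1) equals $P^t(w,x)P^{3L-t}(x,W)/Z(w)$, so (1) follows from Proposition~\ref{prop:net}(a). By (1), first legs contribute at most $2k\Gamma(u,x)$ to (2). Last legs contribute at most
\[
k\sum_{t=0}^L\sum_{w\in W}\frac{P^{3L-t}(w,x)P^t(x,u)}{Z(w)}\leq2k\Gamma(u,x),
\]
by the symmetry of $P$ and Proposition~\ref{prop:net}(a). Finally, the expectation in (3) is at most $2k\sum_{t=L}^{2L}P^t(x,W)\leq3k\eps g$.
\end{proof}

\begin{prop}\label{prop:routing}
With positive probability, all of the following hold:
\begin{enumerate}
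\item[(i)] $X^i_s\neq X^i_t$ whenever $|s-t|\geq\tau$;
\item[(ii)] the middle of each walk is disjoint from all other walks;
\item[(iii)] legs of different walks are disjoint if their roots are different;
\item[(iv)] at most $10k$ walks end at each point of $W$;
\item[(v)] $F$ has no cycle of length between $2$ and $\ell_0:=\lfloor\log n/(9\log T)\rfloor$;
\item[(vi)] $\cut_F(S)\geq|S|$ for every $S\subseteq W$ with $|S|\leq N/2$.
\end{enumerate}
\end{prop}

\begin{proof}
For each item we list bad events whose absence implies it. Fix an index $i$, and let $w$ be the starting point of $X^i$. We show that each of the six families contributes $O(1/T)$ to the load of $i$. Lemma~\ref{lem:LLL}(2) then finishes the proof. The events for (i)--(iii) involve at most two walks, so there it suffices to sum their probabilities.

\smallskip
\emph{Item (i).} There is one event for each walk. By \eqref{eq:mixing}, the unconditioned walk is at the same place at two given times at least $\tau$ apart with probability at most $1/m$. So the event has probability at most $(3L+1)^2/(0.9\eps m)=O(T^{-56})$.

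\smallskip
\emph{Item (ii).} There is one event for each ordered pair of distinct walks. Condition on $X^i$ and use independence. By Lemma~\ref{lem:occupation}(3), the expected number of other middles meeting $X^i$ is at most $(3L+1)\cdot3k\eps g$. This also accounts for the meetings of the middle of $X^i$ with other middles. By Lemma~\ref{lem:occupation}(1) and (2), the expected number of legs of other walks meeting the middle of $X^i$ is at most
\[
\sum_{t=L}^{2L}\sum_{x}2P^t(w,x)\cdot4k\Gamma(x,W)
=8k\sum_{t=L}^{2L}\sum_{s=0}^LP^{t+s}(w,W)\leq9k\eps g^2.
\]
The total is $O(k\eps L^2)=O(T^{-6})$.

\smallskip
\emph{Item (iii).} There is one event for each pair of distinct walks. By Lemma~\ref{lem:occupation} and Proposition~\ref{prop:net}(b), the first leg of $X^i$ contributes at most
\[
\sum_x2\Gamma(w,x)\cdot4k\Gamma(x,W\setminus\{w\})=8k\Gamma^2(w,W\setminus\{w\})\leq8/T.
\]
For the last leg we sum over its root $u$ and over the position $x$ at time $3L-t$. By Lemma~\ref{lem:occupation}(2) and Proposition~\ref{prop:net}(c), it contributes at most
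\begin{align*}
\sum_{t=0}^L\sum_x\sum_{u\in W}&\frac{P^{3L-t}(w,x)P^t(x,u)}{Z(w)}\cdot4k\Gamma(x,W\setminus\{u\})\\
&\leq\frac{4k}{Z(w)}\sum_{t=0}^L(P^{3L-t}\Phi_W)(w)=O(k\eps g^3)=O(T^{-2}).
\end{align*}

\smallskip
\emph{Item (iv).} For each $u\in W$ and each set of $10k+1$ indices, take the event that all these walks end at $u$. The expected number of walks ending at $u$ is at most $kR(u,W)\leq2k$. Summing over the end point of $X^i$ and over the other $10k$ indices, we bound the load by
\[
e^{k+1}\frac{(2k)^{10k}}{(10k)!}\leq e\Big(\frac{e^{11}}{5^{10}}\Big)^k=O(1/T).
\]

\smallskip
\emph{Item (v).} For each possible cycle of length $\ell\in[2,\ell_0]$, take the event that $\ell$ specified walks have the end points needed to form it. List a cycle involving $X^i$ as $w=w_0,w_1,\dots,w_\ell=w$, with $X^i$ ending at $w_1$. Given this list, there are at most $2k$ choices of index for each further edge, and the event has probability at most $\prod_rR(w_r,w_{r+1})$. By Corollary~\ref{cor:R}, the load is at most
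\[
\sum_{\ell=2}^{\ell_0}e^{\ell/10}(2k)^{\ell-1}R^\ell(w,w)
\leq\sum_{\ell\geq2}(3k\beta)^\ell+\frac1{\sqrt N}\sum_{\ell=2}^{\ell_0}(5k)^\ell.
\]
The first sum is $O(1/T)$. We have $(5k)^{\ell_0}\leq T^{3\ell_0}\leq n^{1/3}$. Moreover $n\geq T^{80}$, so $N\geq0.9\eps n\geq0.9n^{4/5}$. Hence the second term is $O(n^{-1/15})=O(T^{-5})$.

\smallskip
\emph{Item (vi).} Call two points of $W$ \emph{close} if their distance in $G$ is at most $3L$. Call $S\subseteq W$ \emph{admissible} if $1\leq|S|\leq N/2$ and $S$ is connected under closeness. For such a set, let $E_S$ be the event that at most $|S|$ of the $k|S|$ walks starting in $S$ end outside $S$. Every set of size at most $N/2$ splits into admissible components, and no edge of $F$ joins two of them. So (vi) holds if no $E_S$ occurs.

Let $s=|S|$ and $y=\max\{s/N,\beta\}\leq\frac12$. By Corollary~\ref{cor:R}, the probabilities that the individual walks from $S$ end in $S$ have sum at most $ks\cdot\frac43y$. If $E_S$ occurs, then some $(k-1)s$ of these walks all end in $S$. By independence and the inequality of arithmetic and geometric means,
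\[
\PP(E_S)\leq\binom{ks}{s}\Big(\frac{k}{k-1}\cdot\frac{4y}3\Big)^{(k-1)s}
\leq\Big(e^2k\Big(\frac{4y}3\Big)^{k-1}\Big)^s.
\]

We claim that at most $(ey^{-k/4})^s$ admissible sets of size $s$ contain $w$. If $y=s/N$, this follows from $\binom Ns\leq(e/y)^s$. If $y=\beta$, we use the standard fact that a vertex in a graph of valency at most $D$ lies in at most $(eD)^s$ connected sets of size $s$. The closeness graph has valency at most $T^{3L+1}\leq\exp(T^5/4)=\beta^{-k/4}$, so the claim holds in this case too.

Since $E_S$ involves $ks$ walks, the sets of size $s$ contribute at most the $s$-th power of
\[
e^{k/10}\cdot ey^{-k/4}\cdot e^2k\Big(\frac{4y}3\Big)^{k-1}
\leq2e^3k\Big(e^{1/10}\cdot\frac43\cdot2^{-3/4}\Big)^k\leq2e^3k\,(0.9)^k.
\]
The sum over $s\geq1$ is $O(1/T)$, as required.
\end{proof}

\section{Spanning expanders of large girth}\label{sec:main}

We first turn the walks into a subgraph.

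\begin{prop}\label{prop:subgraph}
Under the assumptions of Section~\ref{sec:net}, the graph $G$ has a spanning subgraph $H$ with $\girth(H)\geq T\log n$ and $h(H)\geq T^{-91}$.
\end{prop}

\begin{proof}
Fix walks as in Proposition~\ref{prop:routing}. By (i), $F$ has no loops. Since $\ell_0\geq8$, item (v) shows that $F$ is simple, with $\girth(F)\geq\log n/(9\log T)$. By (iv) and (vi), $d(F)\leq11k$ and $h(F)\geq1$.

For $w\in W$, let $B_w$ be the union of all legs with root $w$. This set contains $w$, is connected, and has at most $11kg$ elements. The sets $B_w$ are pairwise disjoint, by (iii) for legs of different walks and by (i) for the two legs of one walk.

Consider a walk $X^i$ from $w$ to $w'$. Let $a$ be the last time at which it lies in its first leg, and let $b$ be the first time at which it lies in its last leg. By (i),
\[
L\leq a<L+\tau\qquad\text{and}\qquad2L-\tau<b\leq2L.
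\]
Choose a path $\gamma_i$ from $X^i_a\in B_w$ to $X^i_b\in B_{w'}$ which uses only edges traversed during $[a,b]$. Its interior vertices lie in the middle of $X^i$ and in neither of its legs. By (ii), they belong to no set $B_u$ and to no other path $\gamma_j$.

These paths are long. Indeed, label each vertex visited by $X^i$ with the time of its first visit. By (i), the labels at the two ends of a traversed edge differ by at most $\tau$. The label of $X^i_a$ is at most $a$, and the label of $X^i_b$ is $b$. Hence $\gamma_i$ has length at least $(L-2\tau)/\tau\geq T^2/2$.

Let $H_0$ consist of a spanning tree of each $G[B_w]$ and all the paths $\gamma_i$. A cycle of $H_0$ cannot stay inside one tree, and it traverses completely each $\gamma_i$ of which it uses an edge. The corresponding edges of $F$ form a closed trail, so there are at least $\girth(F)$ of them. Therefore
\[
\girth(H_0)\geq\frac{T^2}2\cdot\frac{\log n}{9\log T}\geq T\log n.
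\]

Every piece is connected and meets $W\subseteq V(H_0)$. So it has a spanning forest in which each tree contains exactly one vertex of $H_0$. Let $H$ be the union of $H_0$ and these forests. Then $H$ is a spanning subgraph of $G$, and it has the same cycles as $H_0$.

For $w\in W$, take $B_w$ together with the interiors of the $k$ paths $\gamma_i$ whose walks start at $w$. Let $D_w$ consist of these vertices and the trees attached to them. The sets $D_w$ partition $V$ and are connected in $H$, and
\[
|D_w|\leq12kg\cdot2Tm\leq T^{88}.
\]
If $X^i$ goes from $w$ to $w'$, then the last edge of $\gamma_i$ joins $D_w$ to $D_{w'}$. By Lemma~\ref{lem:clusters}, $h(H)\geq(11k+2)^{-1}T^{-88}\geq T^{-91}$.
\end{proof}

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ such that, for every $M\geq1$, every graph $G$ on $n$ vertices with $h(G)\geq\varphi\,d(G)>0$ has a spanning subgraph $H$ with
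\[
\girth(H)\geq M\log n,\qquad h(H)\geq c\,(\varphi^2/M)^{91},\qquad d(H)\leq c^{-1}\varphi^{-2}.
\]
\end{thm}

\begin{proof}
Note that $\varphi\leq1$. Let $G'$, $b$ and $C$ be given by Lemma~\ref{lem:sparsify}. Then $G'$ is connected. Its valencies are the diagonal entries of $\Delta_{G'}$, so $d(G')\leq b\leq C\varphi^{-2}$. The matrix $P=I-\Delta_{G'}/b$ is symmetric and stochastic, and $\|P-\Pi_V\|\leq1-\varphi^2/C$.

Put $T=\lceil AM\varphi^{-2}\rceil$, where $A\geq C$ is a sufficiently large absolute constant. If $n\geq2T^{80}$, then $G'$ and $P$ satisfy the assumptions of Section~\ref{sec:net}, and we apply Proposition~\ref{prop:subgraph}. Otherwise we let $H$ be a spanning tree of $G'$, so that $\girth(H)=\infty$ and $h(H)\geq2/n\geq T^{-80}$.
\end{proof}

\begin{cor}\label{cor:conj}
Let $K\geq1$. Every graph $G$ with $h(G)\geq\varphi\,d(G)>0$ has a spanning subgraph $H$ with
\[
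\girth(H)\geq K\diam(G)\qquad\text{and}\qquad h(H)\geq c\,(\varphi^3/3K)^{91}.
\]
In particular, Conjecture~\ref{conj} holds.
\end{cor}

\begin{proof}
A ball in $G$ containing at most half of the vertices grows by a factor of at least $1+\varphi\geq2^\varphi$ when its radius increases by one. Hence $\diam(G)\leq3\varphi^{-1}\log n$. Apply Theorem~\ref{thm:main} with $M=3K/\varphi$.
\end{proof}

\begin{rem}
The same estimate gives $\diam(H)\leq3(d(H)/h(H))\log n$. So the ratio of the diameter of $H$ to its own girth is also bounded in terms of $\varphi$ and $K$.
\end{rem}

The next example shows that the valency cannot be ignored, whether the Cheeger constant is defined by edges or by vertices. It uses the familiar gap between vertex expansion and spectral expansion in high dimensions (cf.~\cite{KLT}).

\begin{ex}\label{ex}
Let $Y$ be the graph on $\{0,1\}^{r^2}$ in which distinct points at Hamming distance at most $r$ are adjacent. Write $\partial S$ for the outer vertex boundary. In the ordinary cube of dimension $r^2$, Harper's inequality \cite{Har} gives $|\partial S|\geq c_0r^{-1}|S|(1-|S|/|Y|)$ for an absolute constant $c_0>0$. Iterating this $r$ times, we find an absolute constant $c_1>0$ such that
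\[
|\partial S|\geq c_1|S|(1-|S|/|Y|)\qquad\text{for all }S\subseteq Y.
\]
Let $X$ be a member of a fixed sequence of cubic expanders with $|X|\geq|Y|$. After decreasing $c_1$, it satisfies the analogous inequality.

Let $G$ be the Cartesian product of $Y$ and $X$, with $n$ vertices. The variance of $\chi_S$ on the product is at most the sum of its mean variances along the two factors. Applying the two inequalities along the factors therefore gives $|\partial S|\geq\frac12c_1|S|(1-|S|/n)$ in $G$. So the vertex and edge Cheeger constants of $G$ are at least $c_1/4$. Moreover, $\diam(G)\geq\diam(X)\geq c_2\log n$ for an absolute constant $c_2>0$.

Now fix $\delta>0$, and let $H$ be a spanning subgraph of girth at least $\delta\diam(G)$. By the Moore bound \cite{AHL}, $H$ has at most $C_\delta n$ edges. Each edge changes at most $r$ of the $r^2$ coordinates of $Y$. Hence some coordinate splits the vertices into two equal halves with at most $C_\delta n/r$ edges of $H$ between them. Both Cheeger constants of $H$ are then at most $2C_\delta/r$, which tends to $0$ as $r\to\infty$.
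\end{ex}

\section{Asymptotic expanders}\label{sec:asymptotic}

Let $\{X_n\}_{n\in\N}$ be connected graphs of valency at most $d$, with $|X_n|\to\infty$. For bounded valency, \cite[Definition~3.12]{LNSZ} takes the following form. The sequence consists of \emph{asymptotic expanders} if for every $\alpha>0$ there is $c_\alpha>0$ such that
\[
\cut_{X_n}(A)\geq c_\alpha|A|\qquad\text{whenever}\qquad\alpha|X_n|\leq|A|\leq|X_n|/2.
\]
By \cite[Proposition~3.9 and Theorem~3.11]{LNSZ}, this is equivalent to the quasi-locality of the averaging projection, that is, to
\begin{equation}\label{eq:ql}
\lim_{r\to\infty}\sup\Big\{\frac{|A||B|}{|X_n|^2}:n\in\N,\ A,B\subseteq X_n,\ \operatorname{dist}(A,B)\geq r\Big\}=0.
\end{equation}

\begin{thm}\label{thm:asymptotic}
If $\{X_n\}_{n\in\N}$ is a sequence of asymptotic expanders as above and $M\geq1$, then there are connected spanning subgraphs $H_n\subseteq X_n$ with $\girth(H_n)\geq M\log|X_n|$ which form a sequence of asymptotic expanders.
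\end{thm}

\begin{proof}
Write $X=X_n$ and $c=c_{1/4}$. We first extract a large expander from $X$, by a standard argument which also underlies the structure theorem of \cite{KLVZ}. Let $A$ be a largest set with $|A|\leq|X|/2$ and $\cut_X(A)\leq c|A|/4$, the empty set being allowed. Then $|A|<|X|/4$. Let $Y$ be the subgraph induced on $X\setminus A$.

We claim that $h(Y)\geq c/4$. Otherwise there is a non-empty $S\subseteq Y$ with $|S|\leq|Y|/2$ and $\cut_Y(S)\leq c|S|/4$. Then $A'=A\cup S$ satisfies $\cut_X(A')\leq c|A'|/4$ and $|A'|<5|X|/8$. By maximality, $|A'|>|X|/2$. So the complement of $A'$ has size between $3|X|/8$ and $|X|/2$, and
\[
\cut_X(A')\geq3c|X|/8>c|A'|/4,
\]
a contradiction.

Theorem~\ref{thm:main} gives a spanning subgraph $H'$ of $Y$ with girth at least $2M\log|Y|\geq M\log|X|$ and with $h(H')\geq\eta$, where $\eta\in(0,1]$ does not depend on $n$. Form $H_n$ from $H'$ by joining each vertex outside $Y$ to one neighbour that is nearer to $Y$. This creates no cycles.

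Let $0<\alpha\leq1/2$. By \eqref{eq:ql}, there is $r\in\N$, independent of $n$, such that the $r$-neighbourhood $Y_r$ of $Y$ in $X$ misses at most $\alpha|X|/2$ vertices. The graph $H_n[Y_r]$ is obtained from $H'$ by attaching to each vertex a tree with at most $d^{r+1}$ vertices. By Lemma~\ref{lem:clusters}, its Cheeger constant is at least $\eta'=\eta/((d+2)d^{r+1})$. If $\alpha|X|\leq|B|\leq|X|/2$, then both $B$ and its complement contain at least $\alpha|X|/2$ points of $Y_r$. Hence $\cut_{H_n}(B)\geq\eta'\alpha|X|/2\geq\eta'\alpha|B|$.
\end{proof}

In the language of \cite{LNSZ}, a quasi-local averaging projection thus remains quasi-local after deleting suitable edges which destroy all cycles shorter than $M\log|X_n|$.

\section{Open questions}\label{sec:questions}

Let $H$ be a connected graph on $n$ vertices with girth at least $M\log n$, where $M$ is large. By the Moore bound \cite{AHL}, its average valency is at most $2+O(1/M)$, so it is a tree together with $O(n/M)$ further edges. Splitting the tree at a centroid shows that $h(H)=O(1/M+d(H)/n)$. Hence the exponent of $M$ in Theorem~\ref{thm:main} cannot be smaller than $1$.

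\begin{question}
For fixed $\varphi$, can one achieve $\girth(H)\geq M\log n$ with $h(H)\geq c(\varphi)/M$?
\end{question}

Our construction adds few edges to a spanning tree, even when $G$ has large valency. It therefore says nothing about keeping the Cheeger constant large.

\begin{question}
Fix $\varphi>0$ and $D\geq1$. If $d(G)$ is sufficiently large and $h(G)\geq\varphi\,d(G)$, what is the largest girth that can be guaranteed for a spanning subgraph with Cheeger constant at least $D$?
\end{question}

\end{document}
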